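\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corol}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Pj}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\hh}{\hat h}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\WW}{\mathcal W}
\newcommand{\XX}{\mathcal X}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}

\title{The dynamical Manin--Mumford and Bogomolov conjectures for hypersurfaces of $\Pj^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be an endomorphism of $\Pj^k$ defined over $\Qb$, with empty exceptional set. We prove that a hypersurface is preperiodic as soon as its preperiodic points, or its points of arbitrarily small canonical height, are Zariski dense in it. This establishes Zhang's conjectures for hypersurfaces on a dense Zariski open set of endomorphisms, in every dimension and degree.
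\end{abstract}

\section{Introduction}

Let $f:\Pj^k\to\Pj^k$ be a holomorphic endomorphism of algebraic degree $d\ge2$, where $k\ge 2$. Its Green current $T$ has H\"older continuous potentials and satisfies $f^*T=dT$. The equilibrium measure $\mu=T^k$ is mixing, gives no mass to pluripolar sets and has positive Lyapunov exponents, see \cite{DS2}. We set $J:=\supp\mu$. A subvariety is \emph{preperiodic} if it has finitely many images under the iterates of $f$.

The dynamical Manin--Mumford conjecture of Zhang \cite{Z1,Z3} predicts that a subvariety in which preperiodic points are Zariski dense is preperiodic. The dynamical Bogomolov conjecture predicts the same for points of small height. Both need a correction on some abelian varieties \cite{GTZ}. They were proved for split maps of $(\Pj^1)^n$, with the expected exceptions, by Ghioca, Nguyen and Ye \cite{GNY1,GNY2}. On projective spaces, the first one was proved by Fakhruddin \cite{F2} for very general complex endomorphisms. Dujardin, Favre and Ruggiero \cite{DFR} proved it for regular polynomial maps of the plane and curves having a point at infinity which is not eventually superattracting. See \cite{GT} for the distribution of the special subvarieties in families, and \cite{GZ} for H\'enon maps.

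We prove both conjectures for hypersurfaces of $\Pj^k$, under the single assumption that $f$ has no exceptional set. The link between arithmetic and dynamics is provided by the distortion theorem of Berteloot and Dupont \cite{BD2}.

\medskip

Here is the setting. We say that $f$ has \emph{no exceptional set} if no proper non-empty algebraic subset $\mathcal E$ satisfies $f^{-1}(\mathcal E)\subset\mathcal E$. The iterates of $f$ then have the same property. We assume that $f$ is defined over a number field $K\subset\C$, which we enlarge when necessary. Let $\bar L$ be the line bundle $\mathcal O(1)$ with its canonical adelic metric \cite{Z1}. The canonical height of an effective cycle $A$ of dimension $j$ is $\hh(A):=\bar L^{j+1}\cdot A\ge0$. It vanishes on preperiodic subvarieties, and the images of a subvariety of height zero have height zero.

\begin{thmA}
Let $f$ be an endomorphism of $\Pj^k$ of degree $d\ge2$, defined over $\Qb$ and with no exceptional set. For an irreducible hypersurface $Z$ defined over $\Qb$, the following are equivalent:
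\begin{enumerate}
\item $Z$ is preperiodic;
\item the preperiodic points of $f$ which lie on $Z$ are Zariski dense in $Z$;
\item for every $\epsilon>0$, the set $\{x\in Z(\Qb):\hh(x)<\epsilon\}$ is Zariski dense in $Z$;
\item $\hh(Z)=0$.
\end{enumerate}
\end{thmA}

The implications $1\Rightarrow2\Rightarrow3\Leftrightarrow4$ are known \cite{F1,Z1}, and we prove $4\Rightarrow1$. The maps with no exceptional set contain a dense Zariski open set \cite{DS1,DS2}, so we obtain the following statement.

\begin{corol}
For all $k,d\ge2$, there is a dense Zariski open set $\mathcal H$ of endomorphisms of $\Pj^k$ of degree $d$ with the following property. For every $f\in\mathcal H(\Qb)$ and every irreducible hypersurface $Z$ over $\Qb$ which is not preperiodic, there is $\epsilon>0$ such that the points of $Z$ of height less than $\epsilon$ lie in a proper algebraic subset of $Z$.
\end{corol}

The proof rests on the observation that the intersections of images of a hypersurface of height zero have small height, and hence equidistribute. We deduce that these images converge on average to $T$, so that $T$ is partly made of pieces of hypersurfaces (Theorem B). Inverse branches straighten these pieces, and this forces $f$ to have an algebraic structure. The same method applies to maps with infinitely many periodic hypersurfaces (Section \ref{appli}).

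Besides \cite{BD2}, we use the equidistribution theorem of Yuan \cite{Y} and the characterization of Latt\`es maps in \cite{BD1}. Our treatment of woven currents adapts ideas of \cite{BLS,BrD,Du,Di}, and the energy estimates follow Cegrell \cite{Ce} and B\l ocki \cite{Bl}. Lemma \ref{alg} is in the spirit of the local-to-global results of \cite{DFG,JX}. The ramification formula in Subsection \ref{typeS} comes from Favre and Pereira \cite{FP}.

Subvarieties of higher codimension, maps with an exceptional set and maps with transcendental coefficients are not treated here.

\section{Proof of Theorem A}\label{proofA}

In this Section we deduce Theorem A from an equidistribution statement, Theorem B. From now on $f$ is defined over $K$ and has no exceptional set. We write $T=\omega+dd^c\phi_0$, where $\omega$ is the Fubini--Study form, and $H$ denotes the hyperplane class. We use repeatedly the following result of Dinh and Sibony \cite{DS1}:
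\begin{equation}\label{DS}
d^{-n}(f^n)^*S\to T\quad\text{for every positive closed $(1,1)$-current $S$ of mass $1$.}
\end{equation}

\subsection{Hypersurfaces of height zero and woven currents}

A \emph{woven current} on an open set $U$ is a current $\alpha=\int[\Gamma]\,d\alpha(\Gamma)$, where the positive measure, also denoted $\alpha$, is carried by smooth closed hypersurfaces of $U$. The elements of its support are its \emph{leaves}. We write $\Gamma_1\pitchfork\dots\pitchfork\Gamma_j$ for the set of points where $j$ hypersurfaces meet transversally.

\begin{thmB}
Let $(R_N)$ be a sequence of effective $\Q$-divisors of degree $1$ defined over $K$. Assume that:
\begin{itemize}
\item[(a)] all the components of the $R_N$ have height zero, and each hypersurface is a component of finitely many $R_N$ only;
\item[(b)] $f_*R_N-d^{k-1}R_N\to0$ in the sense of currents;
\item[(c)] the normalizations $Y^\nu$ of these components satisfy $K_{Y^\nu}\cdot H^{k-2}\le C\deg Y$, for some constant $C$.
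\end{itemize}
Then $R_N\to T$. Moreover, there is a woven current $\alpha\le T$ on an open subset of an affine chart with the following properties. Its leaves form a compact family of graphs, they are limits of local branches of $\supp R_N$ as $N\to\infty$, and $\Gamma_1\pitchfork\dots\pitchfork\Gamma_k\ne\emptyset$ for a set of $k$-tuples of positive measure.
\end{thmB}

The proof is given in Section \ref{proofB}. Suppose that $\hh(Z)=0$ and that $Z$ is not preperiodic, and set
\begin{equation}\label{RN}
Z_n:=f^n(Z),\qquad R_N:=\frac1N\sum_{N\le n<2N}\frac{[Z_n]}{\deg Z_n}.
\end{equation}
Properties (a) and (b) are clear. Let $e$ be the degree of $Z^\nu\to Z_n^\nu$. We have $e\deg Z_n=d^{n(k-1)}\deg Z$, and the ramification formula gives
\begin{equation}\label{canon}
e\,K_{Z_n^\nu}\cdot H^{k-2}\le d^{n(k-2)}K_{Z^\nu}\cdot H^{k-2}.
\end{equation}
Hence (c) holds.

Until Subsection \ref{end}, $(R_N)$ is any sequence as in Theorem B. We call \emph{piece} a woven current $\alpha\le T$ whose leaves are limits of local branches of hypersurfaces $f^n(\supp R_N)$, with $n\ge0$ and $N\to\infty$. If $\alpha$ is a piece and $g$ is an inverse branch of $f^n$, then $d^ng^*\alpha$ is a piece. A positive closed current dominated by $T$ has continuous potentials. Fubini's theorem thus gives, for any pieces $\alpha_1,\dots,\alpha_j$,
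\begin{equation}\label{dom}
\int[\Gamma_1\pitchfork\dots\pitchfork\Gamma_j]\wedge T^{k-j}\,d\alpha_1(\Gamma_1)\cdots d\alpha_j(\Gamma_j)\le\mu .
\end{equation}

We say that $f$ is a \emph{Latt\`es map} if $\Pj^k$ is the quotient of an abelian variety by a finite group, and $f$ lifts to an affine map. By \cite{BD1}, this holds if and only if $\mu$ is absolutely continuous. By ergodicity, it is enough that $\mu$ has a non-zero absolutely continuous part.

\subsection{Inverse branches}

Let $\Lambda>0$ be the smallest Lyapunov exponent of $\mu$, and fix $\epsilon<\gamma\ll\Lambda$. The distortion theorem \cite[Theorem A]{BD2} gives the following for almost every orbit $(x_n)_{n\in\mathbb Z}$ of the natural extension of $\mu$. There are constants $r,h$ such that, for $n$ large, the inverse branch sending $x_0$ to $x_{-n}$ is equal to $\varphi_n^{-1}\circ D_n\circ\varphi_0$ on the ball of radius $r$. Here $D_n$ is linear, of norm at most $e^{-n(\Lambda-\gamma-\epsilon)}$. The chart $\varphi_n$ is defined on the ball of center $x_{-n}$ and radius $re^{-n(\gamma+2\epsilon)}$, and it multiplies distances by a factor between $e^{n(\gamma-2\epsilon)}$ and $he^{n(\gamma+3\epsilon)}$.

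We fix a small ball $B$ centered on $J$, contained in an affine chart, and a set $\XX$ of orbits of positive measure, with $x_0\in B$. We choose them so that the above constants are uniform on $\XX$ and the branches are defined near $\overline B$. Let $\GG_n$ be the set of inverse branches of $f^n$ on $B$ given by $\XX$. The diameters of the images $g(B)$, $g\in\GG_n$, are $O(e^{-n(\Lambda-3\epsilon)})$. By Cauchy's estimates, $d\varphi_n^{-1}$ is constant on the corresponding set up to a factor tending to the identity. Hence, uniformly in $g\in\GG_n$ and $y\in B$,
\begin{equation}\label{dist}
dg(y)=(\Id+o(1))\circ L_g\circ d\varphi_g(y),
\end{equation}
where $L_g$ is a constant matrix and $\varphi_g$ belongs to a compact family of embeddings of $B$ into $\C^k$.

The sets $g(B)$, $g\in \GG_n$, are disjoint and have measure $d^{-kn}\mu(B)$. By mixing, every set of positive measure meets at least $cd^{kn}$ of them for $n$ large, where $c>0$ depends on the set. In particular, every open set meeting $J$ contains $c'd^{kn}$ of them. So any object defined near a point of $J$ can be pulled back to $B$.

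\begin{lem}\label{zoom}
Let $\Psi$ be a Borel map from $\Pj^k$ to a separable metric space, and let $\mu(A)>0$. There are $x^*\in A$ and, along a subsequence, branches $g_n\in\GG_n$ such that $g_n(B)\to x^*$, $\Psi\circ g_n\to\Psi(x^*)$ in $\mu$-measure on $B$, and $\varphi_{g_n}$ converges to an embedding $\varphi$.
\end{lem}

\begin{proof}
We may assume that $A$ is compact and $\Psi|_A$ is continuous. Given $\delta>0$, choose a compact set $A'\supset A$ of measure greater than $1-\delta^2$ on which $\Psi$ is continuous. At most $\delta d^{kn}/\mu(B)$ sets $g(B)$ have more than a fraction $\delta$ of their mass outside $A'$. For $\delta$ small and $n$ large, one of the other sets meets $A$. Let $\delta\to0$ and extract a subsequence.
\end{proof}

\subsection{Invariant structures are algebraic}\label{covers}

The next lemma is proved in the Appendix.

\begin{lem}\label{alg}
Let $e,e'$ be nowhere vanishing holomorphic $j$-vector fields on $B$, and let $B'\Subset B$. Assume that, for infinitely many $n$, at least $cd^{kn}$ inverse branches $g:B\to B'$ of $f^n$ satisfy $f^n_*(e|_{g(B)})=\lambda_ge'$, for some function $\lambda_g$. Then the ratios of the coefficients of $e'$ are algebraic functions. If $\lambda_g$ is a constant $\lambda_n$ which only depends on $n$, with $\log|\lambda_n|=O(n)$, then the coefficients themselves are algebraic.
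\end{lem}

Outside its critical set, $f$ acts injectively on the fibers of the bundles of tangent planes, of volume elements, and of tuples of such objects. Let $W$ be an invariant irreducible subvariety of one of these bundles, generically finite over $\Pj^k$. Let $p:X\to\Pj^k$ be the normalization of $\Pj^k$ in the function field of $W$. Then $f$ lifts to a finite map $f':X\to X$, polarized by $p^*\mathcal O(1)$. Its equilibrium measure is a multiple of $p^*\mu$, and it is mixing \cite{Gu}.

Since $f'$ is bijective on the generic fibers of $p$ and $f$ is flat, $(p,f')$ identifies $X$ with the normalization of the fiber product of $f$ and $p$. Therefore:
\begin{equation}\label{cart}
\begin{array}{l}
f'\text{ maps }p^{-1}(x)\text{ onto }p^{-1}(f(x))\text{ for every }x,\\
\text{and }f'\text{ is \'etale above the points where $f$ is \'etale.}
\end{array}
\end{equation}
In particular $f'$ has no exceptional set.

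\begin{lem}\label{irred}
Let $\WW$ be a non-empty set of non-constant holomorphic functions on $B$, which is stable under composition with all the inverse branches $g:B\to B$. Then the differentials of the elements of $\WW$ have generic rank $k$.
\end{lem}

\begin{proof}
Otherwise their common level sets define a foliation $\mathcal D$ of codimension $r$, with $0<r<k$, and $g^*\mathcal D=\mathcal D$ for all $g$. Taking $g(B)$ in the regular locus, we see that $\mathcal D$ is regular on $B$. By Lemma \ref{alg}, its graph $W_0$ lies in an irreducible variety $W$, generically finite over $\Pj^k$. This variety is invariant under $f^n$ for all large $n$, hence under $f$.

Suppose that the associated cover $p$ has degree at least $2$. By mixing, some orbit of $f'$ lying above an element of $\XX$ has its term of index $0$ in $W_0$, and its term of index $-n$ in another sheet over a compact part of $B$, with $n$ large. This contradicts $g^*\mathcal D=\mathcal D$. So $\mathcal D$ extends to an invariant singular foliation of $\Pj^k$.

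This foliation is defined by a form $\xi\in H^0(\Omega^r(a))$ with no zero in codimension one, and $a>0$. Thus $f^*\xi=h\xi$, where $h$ is a polynomial of degree $(d-1)a>0$. At a generic point of a component of $\{h=0\}$ we can write $f=(x_1^e,x_2,\dots,x_k)$. The vanishing of $f^*\xi$ shows that $\mathcal D$ is tangent to the image $E$ of this component. Then $\mathcal D$ is tangent to all the hypersurfaces $f^{-n}(E)$, and (\ref{DS}) gives $\xi\wedge T=0$ on $B$. So $T$ vanishes on the leaves of $\mathcal D$, which contradicts Lemma \ref{maxi}.
\end{proof}

\begin{lem}\label{pluri}
If a non-zero rational pluricanonical form $\Omega$ satisfies $(f^n)^*\Omega=c\,\Omega$ for some $n\ge1$, then $f$ is a Latt\`es map.
\end{lem}

\begin{proof}
The set where the volume form associated with $\Omega$ is not locally integrable is algebraic and totally invariant, hence empty. So this volume form has finite mass, and $(f^n)^*$ multiplies it by $d^{kn}$. By equidistribution of preimages, it is a multiple of $\mu$.
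\end{proof}

\subsection{Straightening the leaves}

We consider pieces on $B$ of the form
\begin{equation}\label{form}
\int w^*\sigma_w\,dm(w),
\end{equation}
where $m\neq0$ is carried by submersions $w:B\to\C$ lying in a finite dimensional vector space, and the $\sigma_w$ are positive measures. We distinguish three types.
\begin{itemize}
\item[(C)] For almost every $w$, the absolutely continuous part of $\sigma_w$ gives mass to every neighbourhood of every point of $w(J\cap B)$.
\item[(R)] Almost every $w$ is real on $J\cap B$, and $\sigma_w$ is a positive multiple of the length measure on $\R$.
\item[(S)] The piece is $w^*\sigma$ for a single $w$, the measure $\sigma$ is singular with respect to area, and $w^*\sigma\wedge T^{k-1}=c\mu$ on $B$ for some $c>0$.
\end{itemize}
Each type is preserved by $\alpha\mapsto d^ng^*\alpha$, and so is the constant $c$ in (S). It therefore suffices to construct such pieces near a point of $J$.

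\begin{prop}\label{types}
There is a piece of type (C), (R) or (S).
\end{prop}

\begin{proof}
Let $\alpha$ be given by Theorem B. We lift the measure (\ref{dom}), with all the $\alpha_i$ equal to $\alpha$, by attaching to each intersection point its $j$ conormal directions. The lift has the form $\int\delta_y\otimes m^j_y\,d\mu(y)$, where $m_y^j$ is a finite measure on $(\Pj^{k-1})^j$. We have $m^k_y\ne0$ on a set $A$ of positive measure. The marginals of $m^k_y$ are dominated by $m^1_y$, so the support of $m^1_y$ spans the cotangent space when $y\in A$.

Apply Lemma \ref{zoom} to $\Psi=(m^1,\dots,m^k)$. We may assume that $L_{g_n}/\|L_{g_n}\|$ converges to a matrix $L\neq0$. The support of $m^1_{x^*}$ contains a covector $\xi_0$ with $\xi_0\circ L\ne0$. We multiply $\alpha$ by a continuous cut-off function which only keeps the leaves whose conormal near $x^*$ is close to $\xi_0$, and we pull back by $d^ng_n^*$.

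By (\ref{dist}), the new leaves converge to affine hyperplanes of the chart $\varphi$, and a conormal $\xi$ becomes $\xi\circ L$ in the limit. Since the new currents are dominated by $T$, a subsequence converges to a piece
$$\int S_\theta\,dm(\theta),\qquad S_\theta=(\theta\circ\varphi)^*\sigma_\theta,$$
where $\theta$ runs over normalized linear forms. Transverse intersections depend continuously on the leaves. Hence, on the set of independent directions, the lifted measures of the limit piece are the limits of the lifted measures. These limits are products of $\mu$ by measures which do not depend on the point. We conclude that for $m^{\otimes j}$-almost every independent tuple,
\begin{equation}\label{const}
S_{\theta_1}\wedge\dots\wedge S_{\theta_j}\wedge T^{k-j}=c(\theta_1,\dots,\theta_j)\,\mu\quad\text{on }B.
\end{equation}
For $j=1$ the constant is positive on a set of positive measure, and we restrict $m$ to that set. From now on we work in the chart $\varphi$. We have $\theta(J)\subset\supp\sigma_\theta$. Moreover $\theta(J)$ has no isolated point, because $\mu$ gives no mass to hyperplanes.

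If $m$ has an atom $\theta$, then a multiple of $S_\theta$ is a piece. Either $\sigma_\theta$ is singular near some point of $\theta(J)$, and we get type (S), or we get type (C).

Assume that $m$ has no atom. We restrict $m$ to a linear subspace $V$ of positive measure and of minimal dimension $r\ge2$. Then almost every tuple $(\theta_0,\dots,\theta_r)$ is in general position in $V$. Let $\ell:\C^k\to\C^r$ be the linear projection defined by $V$. By Lemma \ref{maxi}, there is $y\in J$ such that $T^{k-r}$ does not vanish on the fiber of $\ell$ through $y$. By continuity, the same holds for all the fibers over a neighbourhood $O$ of $\ell(y)$.

Any $r$ of the forms $\theta_i$ are coordinates on $\C^r$, and the product of the corresponding measures $\sigma_i:=\sigma_{\theta_i}$ has $\ell(y)$ in its support. By (\ref{const}), these $r+1$ product measures are proportional on $O$. Write $\theta_0=\sum a_i\theta_i$, with all $a_i\ne0$, and compare the products which omit $\sigma_0$ and $\sigma_r$. We find that, near $\theta_r(y)$, the measure $\sigma_r$ is invariant under the translations by
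$$(a_1/a_r)(t-t'),\qquad t,t'\in\supp\sigma_1\ \text{close to }\theta_1(y).$$
The same holds for any pair of indices. These translations can be arbitrarily small, so each $\sigma_i$ is locally invariant along a real direction.

If $\supp\sigma_1$ is not contained in a real line near $\theta_1(y)$, then $\sigma_r$ is locally invariant under all translations, and it is a multiple of area. Otherwise $\sigma_1$ is locally a multiple of length on a line. One of these two situations occurs, on a neighbourhood of fixed size, for a set of $\theta$ of positive measure. We get type (C) in the first case, and type (R) after an affine change of $\theta$ in the second.
\end{proof}

\subsection{Pieces of type (C) and (R)}

\begin{prop}\label{CR}
If there is a piece of type (C) or (R), then $f$ is a Latt\`es map.
\end{prop}

\begin{proof}
Apply Lemma \ref{irred} to the functions $w$ in the support of $m$ and to their pull-backs. We get $k$ pieces of the given type and a point $y\in J\cap B$ such that $(w_1,\dots,w_k)$ are coordinates near $y$, for a set of tuples of positive measure. By (\ref{dom}), $\mu$ dominates the average of the product measures $\sigma_{w_1}\otimes\dots\otimes\sigma_{w_k}$. For type (C), this average has a non-zero absolutely continuous part, and we are done.

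Consider type (R). Near $y$, the set $J$ is contained in each of the manifolds $\{w_1,\dots,w_k\in\R\}$, and it contains almost all of them. So $J$ coincides near $y$ with one totally real manifold of dimension $k$. Moreover, for a holomorphic volume form $\Omega_0$ which is real on $J$, we have $|\Omega_0|=h\mu$ on $J$, with $h$ bounded. Apply Lemma \ref{zoom} to $h$ and to the set $\{h>0\}$. Then $J\cap B$ is a totally real manifold, and on it
$$|d^{kn}g_n^*\Omega_0|=(h\circ g_n)\mu\longrightarrow h(x^*)\mu .$$
By (\ref{dist}), $g_n^*\Omega_0$ is a constant multiple of $(1+o(1))\,\varphi^*(dz_1\wedge\dots\wedge dz_k)$. Hence $\mu=|\Omega|$ on $J\cap B$, where $\Omega$ is a holomorphic volume form on $B$ which is real on $J$.

It follows that $d^{kn}g^*\Omega=\pm\Omega$ for every inverse branch $g:B\to B$ of $f^n$. By Lemma \ref{alg} applied to the dual $k$-vector field, $\Omega$ is algebraic. For some $n$, the map $\pm d^{kn}f^n_*$ sends its branches bijectively to its branches. Their product is a pluricanonical form to which Lemma \ref{pluri} applies.
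\end{proof}

\subsection{Pieces of type (S)}\label{typeS}

\begin{prop}\label{S}
Assume that there is a piece of type (S) and that $f$ is not a Latt\`es map. Then there are an iterate $f^l$, a cover $p:X\to\Pj^k$ with a lift $f'$ of $f^l$ satisfying (\ref{cart}), and a non-constant morphism $\pi:X\to C$ to a smooth curve, all defined over $\Qb$, such that:
\begin{enumerate}
\item $\pi\circ f'=f_C\circ\pi$, where $f_C$ is an endomorphism of $C$ of degree $d^l$;
\item there are a leaf $\Gamma$ of a piece and a local section $s$ of $p$ such that $\pi\circ s$ is constant on $\Gamma$, and $T^{k-1}\wedge[\Gamma]\ne0$ on the domain of $s$.
\end{enumerate}
\end{prop}

\begin{proof}
Two pieces $w^*\sigma$ and $w'^*\sigma'$ of type (S) which define different foliations are mutually singular. Indeed, the first is carried by the preimage under $w$ of a set of zero area, and this preimage has zero volume in $\sigma'$-almost every level set of $w'$. Hence a sum of pieces of type (S) with distinct foliations is dominated by $T$, and their constants $c$ add up to at most $1$.

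So the foliation $\FF$ of our piece has only finitely many pull-backs under the inverse branches $B\to B$. We may replace it by one of them, and assume that it is fixed by some branch. For infinitely many $n$, a positive proportion of the branches pull $\FF$ back to one and the same foliation. By Lemma \ref{alg}, $\FF$ is algebraic.

The Zariski closure of its graph is thus periodic under $f$. The cycle defines an invariant multivalued foliation $\mathbf W$. Each of its irreducible components contains the foliation of a piece of type (S). By Lemma \ref{irred}, the conormals of $\mathbf W$ span the cotangent space at a generic point.

We replace $f$ by an iterate, and $d$ by its degree, so that $f$ lifts to the Galois cover $p:X\to\Pj^k$ on which $\mathbf W$ splits into foliations $\FF_i$. These are invariant under $f'$. Let $\eta_i$ be a rational $1$-form defining $\FF_i$, numbered so that $\eta_1\wedge\dots\wedge\eta_k\neq0$. Write
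$$\dv(f'^*\eta_i)=f'^*\dv\eta_i+D_i,\qquad \dv(\eta_1\wedge\dots\wedge\eta_k)=\sum_{i\le k}\dv\eta_i+\Theta .$$
The Weil divisors $D_i$ and $\Theta$ are effective, and $D_i$ lies in the ramification divisor $R_{f'}$. Since $f'^*\eta_i$ is a multiple of $\eta_i$ by a rational function, we get
$$f'^*\Theta+R_{f'}=\Theta+\sum_{i\le k}D_i .$$

Suppose that all the $D_i$ vanish. Taking degrees, we obtain $R_{f'}=0$. As $p$ is Galois, its ramification divisor is $p^*\Delta$ for some $\Q$-divisor $\Delta$. The relation $p\circ f'=f\circ p$ gives $f^*\Delta=\Delta+R_f$, so $\deg\Delta=k+1$. A pluricanonical form whose divisor is a negative multiple of $\Delta$ then satisfies the assumption of Lemma \ref{pluri}. This is excluded.

So some $D_i$ is non-zero. As in the proof of Lemma \ref{irred}, $\FF_i$ is tangent to $f'(\supp D_i)$ and to all its iterated preimages. These have infinitely many components, because $f'$ has no exceptional set. By the theorem of Jouanolou and Ghys \cite{Gh}, $\FF_i$ has a rational first integral $\pi:X\dashrightarrow C$ with irreducible generic fiber. It satisfies $\pi\circ f'=f_C\circ\pi$.

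By (\ref{cart}), the above hypersurfaces project to components of preimages of the critical values of $f$, which are defined over $\Qb$. Their conormal varieties are Zariski dense in a component of $\mathbf W$. Hence $\mathbf W$, $X$ and $\pi$ are defined over $\Qb$.

The indeterminacy set of $\pi$ consists of the points which lie on infinitely many fibers. It is totally invariant, hence empty. Comparing the degrees of a fiber and of its pull-back gives $\deg f_C=d$. Finally, the component of $\mathbf W$ defined by $\FF_i$ contains the foliation of a piece of type (S). A suitable leaf of this piece satisfies Item 2.
\end{proof}

\subsection{End of the proof}\label{end}

Let $\hh(Z)=0$. We assume that $Z$ is not preperiodic and use the sequence (\ref{RN}). All the leaves of pieces are then limits of local branches of $Z_n$, with $n\to\infty$.

Suppose first that $f$ is not a Latt\`es map. By Propositions \ref{types} and \ref{CR}, Proposition \ref{S} applies. Choose an ample line bundle $M$ on $C$ with $f_C^*M\simeq M^{\otimes d^l}$, and let $T_M$ be the pull-back by $\pi$ of the curvature of its canonical metric. Both $L:=p^*\mathcal O(1)$ and $L+\pi^*M$ polarize $f'$, and their canonical heights are comparable.

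Let $Z'$ be a component of $p^{-1}(Z_n)$. It has a generic sequence of points which is small for both heights. Applying the equidistribution theorem \cite{Y} twice, we get
$$(p^*T+T_M)^{k-1}\wedge[Z']=c(Z')\;p^*T^{k-1}\wedge[Z'],\qquad c(Z')=\frac{(L+\pi^*M)^{k-1}\cdot Z'}{L^{k-1}\cdot Z'} .$$
If $\pi(Z')$ were a point, this point would have height zero and would be preperiodic. Then $Z'$ and $Z$ would be preperiodic. Hence $c(Z')>1$.

We have $c(f'(Z'))=c(Z')$, and by (\ref{cart}) the varieties $Z'$ form finitely many orbits. So $c(Z')\ge c_0$ for some constant $c_0>1$. Since all the potentials are continuous, the inequality
$$(T+s^*T_M)^{k-1}\wedge[\Gamma]\ge c_0\,T^{k-1}\wedge[\Gamma]$$
passes from the local branches of the $Z_n$ to the leaves of pieces. For the leaf $\Gamma$ of Proposition \ref{S}, the current $s^*T_M$ vanishes on $\Gamma$ and the right hand side is non-zero. This is a contradiction.

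Suppose now that $f$ is a Latt\`es map. Write $\Pj^k=A/\mathsf G$, and let $D$ be an affine lift of $f$. By specialization these data can be taken over $\Qb$, and we put the origin of $A$ at a fixed point of $D$. The $\mathsf G$-invariant Hermitian forms on the tangent space of $A$ correspond to $H^{1,1}(\Pj^k)$, which has dimension one. So the linear part of $\mathsf G$ acts irreducibly. Since $D$ normalizes this finite group, Schur's lemma shows that an iterate of $D$ is scalar. It then preserves every abelian subvariety.

The canonical height of $f$ lifts to a N\'eron--Tate height on $A$. By the Bogomolov conjecture for abelian varieties \cite{Z2}, $Z$ is the image of a translate of an abelian subvariety by a torsion point. Such a translate is preperiodic under $D$. This contradiction proves Theorem A. \qed

\section{Equidistribution of hypersurfaces of height zero}\label{proofB}

We now prove Theorem B. We pass to a subsequence along which $R_N$ converges, and write its limit as
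$$S=T+dd^cu,\qquad \int u\,d\mu=0 .$$
We have to show that $u=0$. Assumption (b) and the equality $f^*\mu=d^k\mu$ give
\begin{equation}\label{eigen}
f_*u=d^{k-1}u ,
\end{equation}
where $f_*$ denotes the sum over the preimages. We set $T_v:=T+dd^cv$, and we call $v$ \emph{$T$-psh} if it is quasi-psh and $T_v\ge0$. For $s>0$, let $u_s:=\max(u,-s)$. Brackets $\langle\,\cdot\,\rangle$ denote non-pluripolar products. We use freely their basic properties and Bedford--Taylor theory, see \cite{BT,BEGZ}.

\subsection*{Step 1: Cycles of small height}

Let $(A_n)$ be a sequence of effective $\Q$-cycles of dimension $j$ defined over $K$. We call it \emph{admissible} if $\deg A_n\le1$, if $\hh(A_n)\to0$, and if each hypersurface over $\Qb$ contains a component of $A_n$ for finitely many $n$ only. For instance, $(R_N)$ is admissible.

We use Yuan's equidistribution theorem for generic sequences of small subvarieties \cite{Y}, see also \cite{Au}. The components of $A_n$ whose normalized height exceeds a given $\eta>0$ have total degree tending to zero. So, if $\deg A_n\to\theta$, the theorem gives
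\begin{equation}\label{yuan}
[A_n]\wedge T^j\to\theta\mu ,
\end{equation}
and the analogous statement holds at every place of $K$. In particular
\begin{equation}\label{ST}
S\wedge T^{k-1}=\mu .
\end{equation}

\begin{lem}\label{small}
Let $(A_n)$ be admissible of dimension $j\ge1$, and let $Y$ be a hypersurface over $K$ with $\hh(Y)=0$. Then $\hh(A_n\cdot Y)\to0$.
\end{lem}

\begin{proof}
Let $P$ be an equation of $Y$. We may assume that $\deg A_n\to\theta$. With the usual weights $n_v$ of the places, the induction formula for heights \cite{CT} reads
$$\hh(A_n\cdot Y)=\deg Y\cdot\hh(A_n)+\sum_vn_v\int\log\|P\|_v\;c_1(\bar L)_v^j\,\delta_{A_n}.$$
The same formula on $\Pj^k$ gives $\sum_vn_v\int\log\|P\|_v\,d\mu_v=\hh(Y)=0$. For all but finitely many $v$, the function $\log\|P\|_v$ is non-positive and has $\mu_v$-integral zero. At the other places we use its upper semicontinuity and (\ref{yuan}). We get $\limsup\hh(A_n\cdot Y)\le0$, and heights are non-negative.
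\end{proof}

\begin{lem}\label{neg}
We have $u=0$ $\mu$-almost everywhere, and $u\le0$ everywhere.
\end{lem}

\begin{proof}
We follow an argument of Dinew \cite{Dw2}. Let $t\in\R$ satisfy $\mu(u=t)=0$, and let $v:=\max(u,t)$. By (\ref{ST}), $T_v\wedge T^{k-1}$ coincides with $\mu$ on $\{u\ne t\}$, hence everywhere, since both have mass $1$. So $dv\wedge d^cv\wedge T^{k-1}=0$. By the Cauchy--Schwarz inequality, $\int\chi(v)\,dd^c\psi\wedge T^{k-1}=0$ for every smooth $\chi$ and every bounded $T$-psh function $\psi$. Thus $A:=\{u>t\}$ has the same mass for $T_\psi\wedge T^{k-1}$ and for $\mu$.

Suppose that $0<\mu(A)<1$. As $T$ has H\"older potentials, there is a bounded $\psi$ with $T_\psi^k=\mu(A)^{-1}1_A\mu$ \cite{Ko,DNS}. The mixed Monge--Amp\`ere inequality \cite{Dw1} gives $T_\psi\wedge T^{k-1}\ge\mu(A)^{-1/k}1_A\mu$, a contradiction. Hence $u$ is almost everywhere equal to a constant, which is $0$. The domination principle gives $u\le0$.
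\end{proof}

\subsection*{Step 2: Finding large graphs}

We fix generic affine coordinates $(z,w)\in\C^{k-1}\times\C$. A \emph{local current} is a woven current $\alpha$ on a box $Q=\mathsf q\times\{|w|<M\}$, where $\mathsf q$ is a polydisc, obtained as follows. Take a bounded family of graphs $w=\gamma(z)$ over $2\mathsf q$. For each $N$, choose some of these graphs contained in $\supp R_N$, and let $\alpha_N$ give each of them the coefficient of its component in $R_N$. Then $\alpha$ is a limit value of $(\alpha_N)$. In particular $\alpha\le S$ on $Q$.

\begin{lem}\label{graphs}
Let $1\le p\le k$. The measure $\langle S^p\rangle\wedge T^{k-p}$ is the supremum of the measures $\langle\alpha^p\rangle\wedge T^{k-p}$, where $\alpha$ runs over the local currents.
\end{lem}

\begin{proof}
Lift the volume measures of the $R_N$ to the space of pairs (point, tangent hyperplane), and assume that the lifts converge. Let $o$ be the center of the projection $z$. As the coordinates are generic, $o$ lies on no $R_N$. Moreover the limit gives no mass to the pairs whose point is at infinity or whose hyperplane contains $o$.

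Let $Y$ be a component of $R_N$, of degree $D$. By (c), the ramification divisor $\mathrm{Ram}$ of $z:Y^\nu\to\Pj^{k-1}$ has degree $O(D)$. Outside $\mathrm{Ram}$, the affine part of $Y^\nu$ is locally a graph $w=\gamma(z)$. We define there the psh function
$$\phi:=\Big(\sup_{\beta\ne0}\frac1{|\beta|}\log^+\big|\partial^\beta\gamma/\beta!\big|\Big)^*,$$
where the star is the upper regularization. Where $\phi<t$, the graph extends over the polydisc of radius $e^{-t}/2$, with bounded oscillation.

\smallskip\noindent\emph{Estimate for the volume.} We claim that
\begin{equation}\label{area}
\lim_{t\to\infty}\limsup_{N\to\infty}\int_{\{\phi\ge t\}}R_N\wedge\omega^{k-1}=0 .
\end{equation}
By the choice of coordinates, it suffices to work in a bounded region and with the Lebesgue measure in $z$. Let $\Delta$ be the sum of $\mathrm{Ram}$ and of the divisors $\{w=0\}$ and $\{w=1\}$ on $Y^\nu$. For $z_0\in\C^{k-1}$, let $n(z_0,r)$ be the mean number of points of $z_*\Delta$ on the complex discs of center $z_0$ and radius $r$. By Crofton's formula, the integral of $n(\cdot,r)$ over a bounded region is $O(r^2D)$.

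Over a generic disc, the components of the preimage which meet $\Delta$ have total degree at most twice the number of points of $z_*\Delta$ on the disc. So all the sheets over $z_0$, except at most $4n(z_0,r)$, extend along at least half of the discs and omit the values $0$ and $1$ there. By Schottky's theorem, those with $|w|\le M$ at $z_0$ are uniformly bounded on the discs of radius $r/2$. By the theorem of Sibony and Wong \cite{SW}, they extend with the same bound to a ball of radius $cr$. Hence $\phi\le t(r,M)$ on these sheets at $z_0$. Letting $r\to0$ proves (\ref{area}).

\smallskip\noindent\emph{Change of weights.} We work on a resolution of $Y^\nu$. At a generic point of a component of $\mathrm{Ram}$ with index $e$ and equation $\tau$, Cauchy's estimates give $\phi\le e\log|1/\tau|+O(1)$, and $e\le2(e-1)$. Near a generic point at infinity, $\gamma$ extends to a polydisc of radius $c|z|$ and is $O(|z|)$, so $\phi$ is bounded. Along the exceptional divisors, $\phi$ has at most logarithmic growth, by the \L ojasiewicz inequality. Therefore
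$$dd^c\phi\ge-2[\mathrm{Ram}]-[E],$$
where $E$ is an effective exceptional divisor, so that $E\cdot H^{k-2}=0$. The function $\max(\phi-t,0)$ satisfies the same inequality. Hence $\Phi:=\min(\phi,t)/t$ is such that $t\,dd^c\Phi$ is the difference of two positive closed currents, each of degree $O(D)$ against $H^{k-2}$.

Let $\psi_1,\dots,\psi_{k-1}$ be smooth $\omega$-psh functions bounded by $s$. Integrating by parts, we get
$$\int\Phi\,R_N\wedge\bigwedge_i(\omega+dd^c\psi_i)\le\int\Phi\,R_N\wedge\omega^{k-1}+\frac{Cs}t .$$
Since $1_{\{\phi\ge t\}}\le\Phi\le1_{\{\phi\ge\sqrt t\}}+1/\sqrt t$, the estimate (\ref{area}) remains true, uniformly, with these weights in place of $\omega^{k-1}$.

\smallskip\noindent\emph{Conclusion.} Fix $s$ and $\epsilon$, and take $t$ large. Choose finitely many disjoint boxes $Q$, with bases much smaller than $e^{-t}$, which carry all but $\epsilon$ of the mass of $\langle S^p\rangle\wedge T^{k-p}$. Let $\alpha_Q$ be a local current obtained from all the sheets which have a point with $\phi<t$ in $Q$. What remains of $R_N$ in $Q$ lies in $\{\phi\ge t\}$. We let $N\to\infty$, and then let the $\psi_i$ decrease to $\phi_0+u_s$ or to $\phi_0$. This gives
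$$\sum_Q\int_Q(S-\alpha_Q)\wedge T_{u_s}^{p-1}\wedge T^{k-p}\le\epsilon .$$
By multilinearity, $\langle S^p\rangle\le\langle\alpha_Q^p\rangle+p\,\langle(S-\alpha_Q)\wedge S^{p-1}\rangle$. So on $\{u>-s\}$, the measures $\langle\alpha_Q^p\rangle\wedge T^{k-p}$ exhaust $\langle S^p\rangle\wedge T^{k-p}$ up to $(p+1)\epsilon$. As $s$ and $\epsilon$ are arbitrary, the lemma follows.
\end{proof}

\subsection*{Step 3: Removing tangencies}

\begin{lem}\label{transv}
For every local current $\alpha$,
$$\langle\alpha^p\rangle\wedge T^{k-p}\le\int[\Gamma_1\pitchfork\dots\pitchfork\Gamma_p]\wedge T^{k-p}\,d\alpha(\Gamma_1)\cdots d\alpha(\Gamma_p).$$
\end{lem}

\begin{proof}
Atoms of $\alpha$ do not contribute to the left hand side, so we may assume that there are none. Let $a:=\int\log|w-\gamma(z)|\,d\alpha$ be the potential of $\alpha$, and let $a_C:=\max(a,-C)$. Let $V$ be an analytic cycle and let $\Xi$ be a product of currents with bounded potentials. On the set $\{a>-C\}$, plurifine locality allows us to replace the factors $dd^ca_C$ one at a time:
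\begin{equation}\label{replace}
[V]\wedge(dd^ca_C)^j\wedge\Xi=\int[V\cdot\Gamma_1\cdots\Gamma_j]\wedge\Xi\;d\alpha^{\otimes j}.
\end{equation}
Only the components of the expected dimension are counted, with their multiplicities.

Thus $\langle\alpha^p\rangle\wedge T^{k-p}$ is the projection of a measure on the set of $(\Gamma_1,\dots,\Gamma_p,y)$. By (\ref{replace}), almost surely $y$ is a smooth point of the support of each $\Gamma_1\cdots\Gamma_i$. Again by (\ref{replace}), once $\Gamma_i$ is given, $y$ almost surely avoids any prescribed pluripolar subset of $\Gamma_i$.

If the intersection is not transverse at $y$, there is a first index $i$ such that $\Gamma:=\Gamma_i$ cuts the manifold $V:=\Gamma_1\pitchfork\dots\pitchfork\Gamma_{i-1}$ along a hypersurface of multiplicity $m\ge2$. It suffices to show that $y$ then lies in a pluripolar subset of $\Gamma$ which does not depend on $V$.

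For $O$ in a countable basis of open sets, let $\mathcal A_O(\Gamma)$ be the set of those $V$ for which $\Gamma\cdot V$ has a multiple component meeting $O$. The indicator functions of these sets belong to a separable $L^1$ space, and $\alpha$ has no atom. So almost every $\Gamma$ is the limit of graphs $\Gamma^{(n)}\ne\Gamma$ such that, for each $O$, the measures of the symmetric differences of $\mathcal A_O(\Gamma)$ and $\mathcal A_O(\Gamma^{(n)})$ are summable. Hence, for almost every $V$, the multiple components of $\Gamma\cdot V$ are approached by multiple components of $\Gamma^{(n)}\cdot V$.

Let $h_n(z)$ be the difference of the functions defining $\Gamma^{(n)}$ and $\Gamma$, and let $\epsilon_n:=\sup_{\mathsf q}|h_n|$. After extraction, the functions $\psi_n:=\log|h_n|/|\log\epsilon_n|$ converge in $L^1_{loc}$ to a psh function $\psi\le-1$ on $\mathsf q$. We view them as functions on $\Gamma$. The set
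$$E_\Gamma:=\{\psi=-\infty\}\cup\{\limsup\psi_n<\psi\}$$
is pluripolar in $\Gamma$.

Suppose that $\psi(y)$ is finite, and fix a small $\delta>0$. By Hartogs' lemma, $h_n$ and $dh_n$ are $O(\eta_n)$ near $y$, where $\eta_n:=\epsilon_n^{-\psi(y)-\delta}$. Take a curve in $V$ through $y$, with parameter $t$, on which the equation $F$ of $\Gamma$ is $t^m$ times a unit. Then $F-h_n$ has a multiple zero $t_n\to0$ on this curve. The vanishing of the derivative gives $|t_n|^{m-1}=O(\eta_n)$. Therefore
$$|h_n(y)|\le|F(t_n)|+O(\eta_n|t_n|)=O\big(\eta_n^{m/(m-1)}\big).$$
Letting $\delta\to0$, we get $\limsup\psi_n(y)\le\frac m{m-1}\psi(y)<\psi(y)$. So $y\in E_\Gamma$.
\end{proof}

\subsection*{Step 4: The leaves meet on the Julia set}

\begin{lem}\label{ac}
For $1\le p\le k$, the measure $\langle S^p\rangle\wedge T^{k-p}$ is absolutely continuous with respect to $\mu$.
\end{lem}

\begin{proof}
Let $(\Sigma_l)$ be an increasing sequence of hypersurfaces over $K$ which exhausts all the hypersurfaces over $\Qb$. Our measure gives no mass to the $\Sigma_l$. By Lemmas \ref{graphs} and \ref{transv} and a countable covering, we are reduced to the following situation. We are given a local current $\alpha$ and small open sets of graphs $\mathcal O_1,\dots,\mathcal O_p$ which are uniformly transverse on a small ball. Let $\beta_i$ be the image of $\alpha|_{\mathcal O_1}\otimes\dots\otimes\alpha|_{\mathcal O_i}$ under the intersection map, restricted to the submanifolds $V$ which lie in no $\Sigma_l$. We must show that $\int[V]\wedge T^{k-p}\,d\beta_p\le\mu$.

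We prove by induction on $i$ that there are an admissible sequence $(A_n)$ of codimension $i$ and measures $\beta_{i,n}$ such that $\int[V]\,d\beta_{i,n}\le[A_n]$ and $\lim\beta_{i,n}\ge\beta_i$. For $i=1$ we take a subsequence of $(R_N)$.

Assume that this holds for some $i<p$, and fix $N$. For $n$ large, the cycle $A_n\cdot R_N$ is well defined and has degree at most $1$. It dominates the intersections of the sheets of $\beta_{i,n}$ with the sheets of $\alpha_N|_{\mathcal O_{i+1}}$. By Lemma \ref{small}, we can choose $n=n(N)\ge N$ so that its height is less than $1/N$. We then delete its components contained in $\Sigma_{l(N)}$, where $l(N)\to\infty$. The new sequence is admissible. The condition $V\subset\Sigma_l$ is closed, so the limit measure still dominates $\beta_{i+1}$ if $l(N)$ grows slowly enough.

For $i=p$, the desired inequality follows from (\ref{yuan}).
\end{proof}

\subsection*{Step 5: Excluding a loss of mass, and conclusion}

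Let $J_q:=\supp T^q$, with $J_0=\Pj^k$. These sets are totally invariant. We prove by decreasing induction that $u=0$ on $J_q$. For $q=k$ this follows from Lemma \ref{neg}, because $\{u<0\}$ is open.

Assume that $u=0$ on $J_{q+1}$, and set $p:=k-q$. Let $\mathcal U$ be the set of bounded $T$-psh functions $v\le0$ which vanish on $J_{q+1}$. For $v_0,\dots,v_p\in\mathcal U$, we define
$$I(v_0,\dots,v_p):=\int-v_0\,dd^cv_1\wedge\dots\wedge dd^cv_p\wedge T^q=\int-v_0\,T_{v_1}\wedge\dots\wedge T_{v_p}\wedge T^q\ge0 .$$
The two integrals agree because $v_0T^{q+1}=0$. The form $I$ is multilinear and symmetric. If $h$ is a difference of elements of $\mathcal U$, then
$$I(h,h,v_2,\dots,v_p)=\int dh\wedge d^ch\wedge T_{v_2}\wedge\dots\wedge T_{v_p}\wedge T^q\ge0 .$$
So $I$ satisfies the Cauchy--Schwarz inequality in any two arguments. With exponents denoting repetitions, the sequence $a\mapsto I(v^a,w^{p+1-a})$ is therefore log-convex for all $v,w\in\mathcal U$.

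On $\{u>-s\}$, the probability measure $T_{u_s}^p\wedge T^q$ coincides with $\langle S^p\rangle\wedge T^q$. On $\{u<-s\}$ it coincides with $\mu$, which vanishes there. By Lemmas \ref{neg} and \ref{ac}, we can write
$$T_{u_s}^p\wedge T^q=\nu+\rho_s ,$$
where $\nu\ll\mu$ does not depend on $s$ and $\rho_s$ is carried by $\{u=-s\}$. Let $m$ be the common mass of the measures $\rho_s$. If $p=1$, then $m=0$ by (\ref{ST}).

Fix $n\ge1$, and set
$$v:=u_1,\qquad w:=\max(d^{-n}u\circ f^n,-1)=d^{-n}u_{d^n}\circ f^n .$$
Both functions belong to $\mathcal U$. The measure $T_w^p\wedge T^q$ is the sum of a measure absolutely continuous with respect to $\mu$ and of $\rho:=d^{-kn}(f^n)^*\rho_{d^n}$. The measure $\rho$ has mass $m$ and is carried by $\{w=-1\}$. Thus $I(v^{p+1})=I(w^{p+1})=m$. We claim that
\begin{equation}\label{key}
I(v,w^p)=m .
\end{equation}

If $m=0$, this follows from log-convexity. Assume that $m>0$, so that $p\ge2$. By (\ref{eigen}),
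\begin{equation}\label{mean}
\int-u\,d\rho=d^{-kn}d^{n(k-1)}\int-u\,d\rho_{d^n}=m .
\end{equation}
Let $c_a:=I(u_s^a,w^{p+1-a})$. We have $c_0=m$, and $c_1\to m$ as $s\to\infty$ by (\ref{mean}). Also $c_p=\int-w\,d\rho_s\le m$, so $c_2\le m$ by log-convexity. Hence $h:=w-u_s$ satisfies
$$I(h,h,w^{p-1})=c_0-2c_1+c_2\longrightarrow0\quad\text{as }s\to\infty .$$
The same holds for $h^+=\max(w,u_s)-u_s$, whose energy is at most that of $h$. By the Cauchy--Schwarz inequality, $\int h^+d\rho=-I(h^+,w^p)\to0$. So $u\ge-1$ almost everywhere for $\rho$, and (\ref{mean}) gives (\ref{key}).

The log-convex sequence $I(v^a,w^{p+1-a})$ takes the value $m$ for $a=0,1$ and $p+1$. It is therefore constant, and $I(v-w,v-w,v^a,w^{p-1-a})=0$ for $0\le a\le p-1$. Since $v=w=0$ on $J$, Lemma \ref{blocki} gives
$$\int u_1\,\omega^p\wedge T^q=\int\max(d^{-n}u\circ f^n,-1)\,\omega^p\wedge T^q .$$
By (\ref{DS}), $d^{-n}u\circ f^n\to0$ in $L^1$. As $T$ has continuous potentials, the right hand side tends to $0$. So the open set $\{u<0\}$ does not meet $J_q$, and the induction is complete.

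For $q=0$ we obtain $S=T$. Lemma \ref{graphs} with $p=k$ now provides a local current $\alpha\le T$ with $\alpha^k\ne0$. By Lemma \ref{transv}, it has the required properties. This proves Theorem B. \qed

\section{An application to periodic hypersurfaces}\label{appli}

Theorem B also applies to periodic hypersurfaces. Combined with Section \ref{proofA}, it shows that they are usually finite in number.

\begin{thm}
Let $f$ be as in Theorem A, and assume that $f$ has infinitely many irreducible periodic hypersurfaces. Then either $f$ is a Latt\`es map, or an iterate of $f$ lifts to a finite cover of $\Pj^k$ on which it preserves a fibration over a curve.
\end{thm}

\begin{proof}
A periodic hypersurface which is not defined over $\Qb$ moves in a family of periodic hypersurfaces defined over $\Qb$. So infinitely many periodic hypersurfaces are defined over $\Qb$. They form infinitely many finite orbits under $f$ and the Galois group of $K$. Let $R_N$ be the average of $[Y]/\deg Y$ over the $N$-th orbit. Properties (a) and (b) of Theorem B hold. If $f^n(Y)=Y$, then (\ref{canon}) gives $K_{Y^\nu}\cdot H^{k-2}\le0$, so (c) holds too. We conclude by Propositions \ref{types}, \ref{CR} and \ref{S}.
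\end{proof}

For all the other maps, Theorem A shows that there are finitely many hypersurfaces $Y_1,\dots,Y_s$ with the following property: every irreducible hypersurface with a Zariski dense set of preperiodic points is mapped onto one of the $Y_i$ by an iterate of $f$.

\section{Appendix}

\subsection{Proof of Lemma \ref{alg}}

Let $x$ be the affine coordinates on $B$. Let $F=(F_0,\dots,F_k)$ be the $n$-th iterate of a fixed homogeneous lift of $f$, evaluated at $(1,x)$. Then $|\log\|F\||\le Cd^n$ near $\overline B$. On the sets $g(B)$, the functions $|F_0|$ and $\|F\|$ are comparable.

For the first assertion, let $\psi_1$ and $\psi_2\not\equiv0$ be two coefficients of $e'$, and let $a_n,b_n$ be the corresponding coefficients of $F_0^{2j}\,df^n(e)$. For the second, take $\psi_1$ and $a_n$ in the same way, with $\psi_2=1$ and $b_n=\lambda_nF_0^{2j}$. In both cases $a_n$ and $b_n$ are holomorphic on $B$, and bounded by $e^{Cd^n}$ on compact subsets. Moreover,
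$$(a_n,b_n)\circ g=\lambda_g\,(F_0\circ g)^{2j}\,(\psi_1,\psi_2).$$

Suppose that $\psi_1/\psi_2$ is not algebraic. Consider the polynomials $P(x,s,t)$ of degree at most $m$ in $x$ and homogeneous of degree $m$ in $(s,t)$. They form a space of dimension at least $cm^{k+1}$, on which $P\mapsto P(x,\psi_1,\psi_2)$ is injective. So we can choose $P$ such that $Q:=P(x,\psi_1,\psi_2)\not\equiv0$ vanishes to order $\nu\ge cm^{1+1/k}$ at the center of $B$. Set
$$h_n:=F_0^m\,P(f^n,a_n,b_n).$$

For $n$ large, $\log|h_n|\le Cmd^n$ on compact subsets of $B$, where $C$ does not depend on $m$. Fix $y$ with $Q(y)\ne0$. Since $dg(y)$ is bounded, $|\lambda_g(y)|$ is bounded from below. Hence $\log|h_n|\ge-Cmd^n$ at the point $g(y)\in B'$. The divisor of $h_n$ therefore has mass $O(md^n)$ on compact subsets of $B$. The potentials of $d^{-n}(f^n)^*\omega$ are uniformly bounded, so the Chern--Levine--Nirenberg inequality gives
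$$\int_{B'}[\dv h_n]\wedge(f^n)^*\omega^{k-1}\le Cmd^{kn}.$$

Each of the $cd^{kn}$ disjoint sets $g(B)$ contributes at least $\int_B[\dv Q]\wedge\omega^{k-1}$ to this integral. By Lelong's inequality, this contribution is at least $c\nu$. Hence $\nu=O(m)$, which is impossible for $m$ large. \qed

\subsection{Two facts from pluripotential theory}

\begin{lem}\label{maxi}
Let $U$ be an open set meeting $J$, and let $\ell:U\to\C^r$ be a holomorphic submersion. There is $y\in J\cap U$ such that $T^{k-r}$ does not vanish on the fiber of $\ell$ through $y$.
\end{lem}

\begin{proof}
Let $U'\Subset U$ be a small ball meeting $J$, and let $G$ be a potential of $T$ near $\overline{U'}$. Let $v\ge G$ be the maximal psh function on $U'$ with boundary values $G$. If the lemma fails, then $G$ is maximal on every fiber which meets $J$. So $v\le G$ on these fibers, hence on $\supp(dd^cG)^k$. By the domination principle, $v=G$. Then $\mu(U')=0$, a contradiction.
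\end{proof}

The second fact is due to B\l ocki \cite{Bl}. We recall the short argument.

\begin{lem}\label{blocki}
Let $p+q=k$, let $v,w$ be bounded $T$-psh functions, and let $h:=v-w$. If $dh\wedge d^ch\wedge T_v^a\wedge T_w^{p-1-a}\wedge T^q=0$ for $0\le a\le p-1$, then $\int h\,\omega^p\wedge T^q=\int h\,d\mu$.
\end{lem}

\begin{proof}
Write $\omega=T_w-dd^c\psi$, with $\psi=\phi_0+w$. Let $\Xi$ be a product of $T^q$ and of $p-2$ factors among $T_v$, $T_w$ and $\omega$. Stokes' formula gives
$$\int dh\wedge d^ch\wedge dd^c\psi\wedge\Xi=\pm\int dh\wedge d^c\psi\wedge(T_v-T_w)\wedge\Xi .$$
By the Cauchy--Schwarz inequality, this vanishes as soon as $dh\wedge d^ch\wedge T_v\wedge\Xi$ and $dh\wedge d^ch\wedge T_w\wedge\Xi$ do. So we can replace the factors $T_v$ and $T_w$ by $\omega$, one at a time. We obtain $dh\wedge d^ch\wedge T^q=0$, hence $dd^ch\wedge T^q=0$. The conclusion follows by writing $T^p-\omega^p=dd^c\phi_0\wedge\sum_i\omega^i\wedge T^{p-1-i}$ and integrating by parts.
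\end{proof}

\end{document}
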